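\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[all]{xy}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Haus}{\mathcal{H}^{d-1}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\ind}{\mathbf{1}}

\title[Bounded Remainder Sets]{Bounded Remainder Sets and the Pairing of their Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
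We extend to every dimension the theorems of Kesten and Oren on sets of
bounded discrepancy for an irrational rotation. A Jordan measurable set of
finite perimeter has bounded remainder exactly when finitely many
translations of the rotation group glue its boundary to itself, reversing the
normals. We deduce a characterization of the convex bodies, the polytopes and
the o-minimally definable sets of bounded remainder. We also solve Hilbert's
third problem for the translation group of the rotation.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper determines, in any dimension, which sets with a boundary of finite
area have bounded discrepancy under an irrational rotation of the torus. The
tools come from geometric measure theory, o-minimal geometry and group
homology. We start with the central notion.

\begin{defn}\label{def:brs}
A vector $\alpha\in\RR^d$ is \textbf{\emph{irrational}} if
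$1,\alpha_1,\dots,\alpha_d$ are linearly independent over $\QQ$. For a
bounded measurable set $S\subseteq\RR^d$ of measure $|S|$, put
\[
\chi_S(x)=\sum_{k\in\ZZ^d}\ind_S(x+k),\qquad
D_n(x)=\sum_{j=0}^{n-1}\chi_S(x+j\alpha)-n|S|.
\]
We call $S$ a \textbf{\emph{bounded remainder set}} if
$\sup_n\|D_n\|_{L^\infty}<+\infty$.
\end{defn}

An irrational vector $\alpha$ is fixed from now on, and we write
\[
\Gamma=\ZZ\alpha+\ZZ^d .
\]
This is a dense subgroup of $\RR^d$. The problem is to recognize the bounded
remainder sets from their shape.

On the line this problem is solved. An interval whose length lies in $\Gamma$
has bounded remainder, as was found by Hecke \cite{Hecke} and Ostrowski. The
converse, conjectured by Erd\H{o}s and Sz\"usz, is Kesten's theorem
\cite{Kesten}. Oren \cite{Oren} treated finite unions of intervals: the
remainder is bounded if and only if the left endpoints can be matched with
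the right endpoints modulo $\Gamma$.

In higher dimension, the early work consists of constructions, results on
boxes and criteria in terms of first return maps (see \cite{Szusz},
\cite{Liardet}, \cite{Rauzy}, \cite{Ferenczi}). The subject also matters for
quasicrystals, since bounded remainder windows give cut-and-project sets at
bounded distance from a lattice \cite{HK}.

The closest work to ours is that of Grepstad and Lev \cite{GL}. They showed
that a Jordan measurable set has bounded remainder if and only if it can be
cut into finitely many Jordan measurable pieces which, after translations in
$\Gamma$, form a parallelepiped spanned by vectors of $\Gamma$. For
measurable sets see \cite{EGKL}. This leaves the task of deciding whether
such a dissection exists. For polytopes, Grepstad and Lev introduced
invariants of Hadwiger type and proved that their vanishing is necessary.
They obtained a full criterion for convex polygons. For convex polytopes in
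dimension $d\ge3$ they gave a necessary condition (central symmetry of the
polytope and of its facets) and a sufficient one (being a zonotope with
vertices in $\Gamma$). To our knowledge, it has remained open whether the
vanishing of the invariants is sufficient in general, and no explicit
criterion was available for convex bodies or for sets with curved boundary.

\medskip

Our main result, Theorem~\ref{thm:main}, says that the answer can be read on
the boundary, just as in Oren's theorem. It has the following consequences,
all of them valid for every irrational $\alpha$.

A convex body has bounded remainder if and only if it is a polytope in which
every facet is equidecomposable with the opposite one by translations in
$\Gamma$ (Theorem~\ref{thm:convex}). For $d\ge2$, no domain with real
analytic boundary has bounded remainder (Corollary~\ref{cor:smooth}). A
semialgebraic or subanalytic set has bounded remainder if and only if its
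outer normals add up to zero along almost every $\Gamma$-orbit
(Theorem~\ref{thm:definable}). For polytopes, convex or not, the necessary
condition of Grepstad and Lev is sufficient (Theorem~\ref{thm:polytope}).

\medskip

The last statement is related to Hilbert's third problem for translations:
do the Hadwiger invariants decide whether two polytopes are equidecomposable
under a given group $G\subseteq\RR^d$? The answer is positive for $G=\RR^d$,
by Hadwiger and Glur \cite{HG} in the plane and by Jessen and Thorup
\cite{JT} and Sah \cite{Sah} in general. It is also positive for lattices, by
Lev and Liu \cite{LL}. We show that it is positive for $\Gamma$, and for
generic finitely generated dense groups, but not for all groups. In the plane
we determine exactly the dense groups for which it is positive
(Theorem~\ref{thm:hilbert}).

\section{Notation, main statements and plan of the paper}\label{s:main}

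Here we collect the definitions and the results, and we reduce the main
theorem to two propositions.

\begin{notation}
We write $\TT^d=\RR^d/\ZZ^d$, and $\Haus$ for the Hausdorff measure of
dimension $d-1$. A set is \emph{negligible} if its $\Haus$-measure is zero.
If $S$ has finite perimeter, then $\partial^*S\subseteq\partial S$ is its
reduced boundary and $\nu_S$ is the outer unit normal on $\partial^*S$ (see
Section~\ref{s:perimeter}). We put $\nu_S=0$ outside $\partial^*S$.
\end{notation}

\begin{defn}
A set $S\subseteq\RR^d$ is \textbf{\emph{admissible}} if it is bounded,
Jordan measurable (that is, $|\partial S|=0$) and of finite perimeter.
\end{defn}

Every bounded set with $\Haus(\partial S)<+\infty$ is admissible. This covers
convex bodies, Lipschitz domains and bounded sets definable in an o-minimal
expansion of the real field.

\begin{defn}\label{def:paired}
The boundary of an admissible set $S$ is \textbf{\emph{paired}} if there are
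finitely many Borel sets $E_1,\dots,E_r$ and vectors
$\gamma_1,\dots,\gamma_r\in\Gamma$ such that:
\begin{enumerate}
\item the $2r$ sets $E_i$ and $E_i+\gamma_i$ are disjoint subsets of
$\partial^*S$, and they cover it up to a negligible set;
\item $\nu_S(x+\gamma_i)=-\nu_S(x)$ for all $x\in E_i$.
\end{enumerate}
\end{defn}

\begin{thm}[Boundary criterion]\label{thm:main}
An admissible set has bounded remainder if and only if its boundary is
paired.
\end{thm}

For $d=1$ this is Oren's theorem. We now specialize it to three classes of
sets, beginning with convex bodies (compact convex sets with nonempty
interior).

\begin{defn}
A \textbf{\emph{polytope}} in an affine subspace $V$ is a finite union of
simplices of dimension $\dim V$. Let $G$ be a subgroup of $\RR^d$. Two
polytopes $A,B$, lying in parallel affine subspaces of the same dimension,
are \textbf{\emph{$G$-equidecomposable}} if there are polytopes
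$A_1,\dots,A_r$ and $g_1,\dots,g_r\in G$ with $A=\bigcup A_i$ and
$B=\bigcup(A_i+g_i)$, the pieces in each union having disjoint relative
interiors.
\end{defn}

\begin{thm}[Convex bodies]\label{thm:convex}
A convex body $K\subseteq\RR^d$ has bounded remainder if and only if it is a
polytope and each facet of $K$ is $\Gamma$-equidecomposable with a facet
having the opposite outer normal.
\end{thm}

\begin{cor}
A centrally symmetric convex polytope with centrally symmetric facets and
with vertices in $\Gamma$ has bounded remainder.
\end{cor}

\begin{proof}
The composition of the symmetry of a facet with the symmetry of the polytope
is a translation which carries this facet onto the opposite one. It sends a
vertex to a vertex, so it belongs to $\Gamma$.
\end{proof}

\begin{cor}\label{cor:smooth}
Let $d\ge2$ and let $S\subseteq\RR^d$ be a nonempty compact $d$-dimensional
submanifold with $C^2$ boundary. If $S$ has bounded remainder, then
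$\partial S$ is not real analytic. If moreover $d$ is even, then the Euler
characteristic of $S$ is zero.
\end{cor}

For tame sets, the finiteness required in Definition~\ref{def:paired} is
automatic. The word ``definable'' refers to an arbitrary o-minimal expansion
of the real field, parameters being allowed (see \cite{vdD}).

\begin{defn}
An admissible set $S$ is \textbf{\emph{balanced}} if, for all $x$ outside a
negligible set, the sum
\begin{equation}\label{eq:balance}
\sum_{\gamma\in\Gamma}\nu_S(x+\gamma)
\end{equation}
has finitely many nonzero terms and is equal to zero.
\end{defn}

\begin{thm}[Definable sets]\label{thm:definable}
A bounded definable set has bounded remainder if and only if it is balanced.
\end{thm}

For a polytope, this condition amounts to finitely many numerical identities,
which we now describe.

\begin{defn}\label{def:hadwiger}
Let $V$ be an affine subspace of dimension $m$. Let $\Pol(V)$ be the additive
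group generated by the indicator functions of the polytopes in $V$, modulo
equality almost everywhere. Suppose that $W$ is a hyperplane of $V$, with one
side declared positive. The \textbf{\emph{jump}} $\partial_Wf\in\Pol(W)$ of
$f\in\Pol(V)$ is the limit of $f$ from the positive side minus its limit from
the negative side.

A \textbf{\emph{flag of rank $k$}} in $V$, where $0\le k\le m$, is a chain
$\Phi=(V_k\subset\dots\subset V_m=V)$ of affine subspaces with
$\dim V_j=j$, together with a positive side of each $V_j$ in $V_{j+1}$. Given
a group $G$ of translations of $V$, set
\[
\omega_\Phi(f)=\int_{V_k}\partial_{V_k}\cdots\partial_{V_{m-1}}f,
\qquad
H^G_\Phi(f)=\sum_{\Psi}\omega_\Psi(f),
\]
where $\Psi$ runs over the distinct $G$-translates of $\Phi$. Only finitely
many terms are nonzero. The maps $H^G_\Phi$ are the
\textbf{\emph{Hadwiger invariants of rank $k$}} of $G$.
\end{defn}

These maps are additive and invariant under $G$, and the one of rank $m$ is
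the integral. The invariants of a polytope are those of its indicator
function. For $G=\Gamma$ they are, up to sign conventions, the invariants of
\cite{GL}, where the ``only if'' part of the next theorem is proved.

\begin{thm}[Polytopes]\label{thm:polytope}
A polytope in $\RR^d$ has bounded remainder if and only if all its Hadwiger
invariants of rank less than $d$, for the group $\Gamma$, vanish.
\end{thm}

For a subgroup $G$ of $\RR^d$, let $\Lambda^dG$ be its $d$-th exterior power
over $\ZZ$ and let $\det\colon\Lambda^dG\to\RR$ be the determinant. Let
$R_G\subseteq\ker(\det)$ be the subgroup generated by the products
$g_1\wedge\dots\wedge g_d$ of vectors which are linearly dependent over
$\RR$.

\begin{thm}[Equidecomposability]\label{thm:hilbert}
Let $G$ be a dense subgroup of $\RR^d$. Suppose that $d=2$, or that $G$ meets
every linear hyperplane in a discrete group. The following are equivalent:
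\begin{enumerate}
\item any two polytopes in $\RR^d$ with the same Hadwiger invariants for $G$,
volume included, are $G$-equidecomposable;
\item $\ker(\det)=R_G$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lem:discrete}
Let $G\subseteq\RR^d$ be finitely generated of rank greater than $d$, and
suppose that $\det$ is injective on $\Lambda^dG$. Then $G$ meets every linear
hyperplane in a discrete group, and $G$ is dense. The hypothesis holds for
$G=\Gamma$.
\end{lem}

\begin{proof}
If $G\cap H$ is not discrete, then its rank exceeds the dimension of its real
span. It therefore contains a family of at most $d$ vectors which is
independent over $\ZZ$ and dependent over $\RR$. Complete it to $d$ vectors
of $G$ independent over $\ZZ$. Their product is a nonzero element of
$\ker(\det)$, a contradiction.

The identity component of the closure of $G$ is a linear subspace in which
$G$ is dense. It is nonzero because the rank exceeds $d$, and by the above it
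lies in no hyperplane. Finally, $\Lambda^d\Gamma$ has a basis whose
determinants are $1,\alpha_1,\dots,\alpha_d$.
\end{proof}

\begin{cor}
Two polytopes in $\RR^d$ are $\Gamma$-equidecomposable if and only if they
have the same Hadwiger invariants for $\Gamma$. The same is true for any
group generated by $n>d$ vectors whose $nd$ coordinates are algebraically
independent over $\QQ$.
\end{cor}

\begin{proof}
The maximal minors of a matrix of indeterminates are linearly independent, so
$\det$ is injective in both cases. Apply Lemma~\ref{lem:discrete} and
Theorem~\ref{thm:hilbert}.
\end{proof}

The two directions of Theorem~\ref{thm:main} come from the following two
statements.

\begin{prop}[Integration of a paired boundary]\label{prop:integrate}
An admissible set with paired boundary has bounded remainder.
\end{prop}

\begin{prop}[Sums between two visits]\label{prop:local}
Let $S$ be a Jordan measurable bounded remainder set. There is a nonempty
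open $\ZZ^d$-periodic set $U\subseteq\RR^d$ with the following property. If
$a<b$ are integers and $x+a\alpha$, $x+b\alpha$ belong to $U$, then the
function $\sum_{a\le j<b}\chi_S(\cdot+j\alpha)$ is almost everywhere constant
on a neighbourhood of $x$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
One direction is Proposition~\ref{prop:integrate}. For the other, let $S$ be
an admissible bounded remainder set and take $U$ from
Proposition~\ref{prop:local}. The rotation of $\TT^d$ by $\alpha$ is minimal,
so there is $N$ such that any $N$ consecutive points of any orbit include a
point of $U$. Put
\[
a(x)=\max\{j\le0: x+j\alpha\in U\},\qquad
b(x)=\min\{j>0: x+j\alpha\in U\}.
\]
Write $x\sim y$ if $x+a(x)\alpha\equiv y+a(y)\alpha$ modulo $\ZZ^d$. This is
a Borel equivalence relation, and the class of $x$ is
\[
\{x+j\alpha+k:\ a(x)\le j<b(x),\ k\in\ZZ^d\}.
\]
Since $S$ is bounded and $b(x)-a(x)\le N$, the differences of equivalent
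points of $\partial^*S$ lie in a fixed finite subset of $\Gamma$.

For $x$ outside a negligible $\Gamma$-invariant Borel set, every point of
$x+\Gamma$ is regular for $S$ in the sense of Section~\ref{s:perimeter}. For
such $x$, Proposition~\ref{prop:local} and Lemma~\ref{lem:blowup} give
$\sum_{y\sim x}\nu_S(y)=0$. By Lemma~\ref{lem:match}, the boundary is paired.
\end{proof}

The paper continues as follows. Section~\ref{s:perimeter} recalls the
structure of sets of finite perimeter and proves the two lemmas just used.
Propositions~\ref{prop:integrate} and~\ref{prop:local} are proved in
Sections~\ref{s:integrate} and~\ref{s:local}. Section~\ref{s:shapes} deals
with convex, smooth and definable sets, and Section~\ref{s:hadwiger} with
polytopes. The results on bounded remainder sets depend on one another as
shown below.
\[
\xymatrix@C=1.2em{
*+[F]{\text{Proposition \ref{prop:integrate}}}\ar[rd] &
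*+[F]{\text{Proposition \ref{prop:local}}}\ar[d] & \\
*+[F]{\text{Corollary \ref{cor:smooth}}} &
*+[F]{\text{Theorem \ref{thm:main}}}\ar[l]\ar[d]\ar[rd] & \\
*+[F]{\text{Theorem \ref{thm:polytope}}} &
*+[F]{\text{Theorem \ref{thm:definable}}}\ar[l]\ar[r] &
*+[F]{\text{Theorem \ref{thm:convex}}}
}
\]

\section{Boundaries of sets of finite perimeter}\label{s:perimeter}

A bounded measurable set $S$ has finite perimeter if the distributional
gradient $\nabla\ind_S$ is a finite measure. We use the following results of
De Giorgi and Federer (see \cite[Theorems 3.59 and 3.61, and Section
2.11]{AFP}).
\begin{enumerate}
\item[(P1)] $\nabla\ind_S=-\nu_S\,\Haus|_{\partial^*S}$.
\item[(P2)] For $x\in\partial^*S$, the sets $(S-x)/\rho$ converge in
$L^1_{\mathrm{loc}}$, as $\rho\to0$, to the half-space
$\{y:y\cdot\nu_S(x)\le0\}$.
\item[(P3)] Call a point \emph{regular} for $S$ if it lies in $\partial^*S$,
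or if $S$ has density $0$ or $1$ there. The points which are not regular form
a negligible set.
\item[(P4)] If $S'$ also has finite perimeter, then $\nu_S=\pm\nu_{S'}$ on
$\partial^*S\cap\partial^*S'$, outside a negligible set.
\end{enumerate}

\begin{lem}\label{lem:blowup}
Let $x+v_1,\dots,x+v_s$ be regular for $S$. If
$\sum_i\ind_S(\cdot+v_i)$ is almost everywhere constant near $x$, then
$\sum_i\nu_S(x+v_i)=0$.
\end{lem}

\begin{proof}
By (P2), there is $c_d>0$ such that, at every regular point $z$,
\[
\lim_{\rho\to0}\int_{|y|\le1}\ind_S(z+\rho y)\,y\,\mathrm{d}y
=-c_d\,\nu_S(z).
\]
Add these identities for $z=x+v_i$. For small $\rho$, the sum of the
integrals is a multiple of $\int_{|y|\le1}y\,\mathrm{d}y=0$.
\end{proof}

\begin{lem}[Matching]\label{lem:match}
Let $S$ be admissible and let $X\subseteq\partial^*S$ be a Borel set with
$\partial^*S\setminus X$ negligible. Let $\sim$ be a Borel equivalence
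relation on $X$. Suppose that the differences of equivalent points lie in a
finite set $F\subseteq\Gamma$, and that $\nu_S$ has sum zero on each class.
Then the boundary of $S$ is paired.
\end{lem}

\begin{proof}
Apply (P4) to $S$ and $S-\gamma$ for $\gamma\in F$. Remove from $X$ the
$\Gamma$-translates of the exceptional sets. This removes whole classes and
only a negligible set. On each remaining class, $\nu_S$ takes two opposite
values, and it takes them equally often.

Order the two halves of each class lexicographically and match their points
in order. We obtain a Borel involution $\sigma$ of $X$ without fixed points,
such that $\sigma(x)-x\in F$ and $\nu_S\circ\sigma=-\nu_S$. The sets
$E_\gamma=\{x:\sigma(x)=x+\gamma\}$, where $\gamma\in F$ is lexicographically
positive, satisfy Definition~\ref{def:paired}.
\end{proof}

\section{Integrating a paired boundary}\label{s:integrate}

A pairing expresses the gradient of $\chi_S$ as the coboundary of a
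vector-valued measure. The point of this section is that, by minimality, this
measure is itself a gradient. Hence no compatibility condition is needed
along the edges of the pieces $E_i$.

\begin{proof}[Proof of Proposition~\ref{prop:integrate}]
Let $T$ denote the operator $f\mapsto f(\cdot+\alpha)$ on distributions. In
the notation of Definition~\ref{def:paired}, write $\gamma_i=j_i\alpha+k_i$
with $j_i\in\ZZ$ and $k_i\in\ZZ^d$. Let $\mu_i$ be the sum of the
$\ZZ^d$-translates of the measure $\nu_S\,\Haus|_{E_i}$. By (P1) and the
pairing,
\[
\nabla\chi_S=\sum_{i=1}^r(T^{-j_i}-1)\mu_i .
\]
Each $T^{-j_i}-1$ is divisible by $T-1$ in $\ZZ[T,T^{-1}]$. Therefore
\begin{equation}\label{eq:cobound}
\nabla\chi_S=(T-1)C,
\end{equation}
where $C=(C_1,\dots,C_d)$ is a finite integer combination of translates of
the $\mu_i$. The measure $C$ is $\ZZ^d$-periodic. Its support $Z$ lies in
finitely many translates of $\partial S+\ZZ^d$. As $S$ is Jordan measurable,
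$Z\ne\RR^d$.

By \eqref{eq:cobound}, each distribution $\partial_pC_q-\partial_qC_p$ is
fixed by $T$, and hence by $\Gamma$. Its support is a closed
$\Gamma$-invariant subset of $Z$. Since $\Gamma$ is dense, this support is
empty. The Poincar\'e lemma for distributions now gives a real distribution
$u$ on $\RR^d$ with $\nabla u=C$.

For $k\in\ZZ^d$, the difference $u(\cdot+k)-u$ is a constant which depends
additively on $k$. It thus equals $\ell\cdot k$ for some $\ell\in\RR^d$, and
$g=u-\ell\cdot x$ is a distribution on $\TT^d$. By \eqref{eq:cobound},
$(T-1)g-\chi_S$ is constant. Integrating over $\TT^d$, we get
\[
(T-1)g=\chi_S-|S|,\qquad\text{so that}\qquad T^ng=g+D_n\quad(n\ge0).
\]

On an open ball $B$ disjoint from $Z$, the distribution $g$ is an affine
function. By the last identity, $g$ is given by a bounded function on
$B+n\alpha$, for each $n\ge0$. Finitely many of these balls cover $\TT^d$.
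Hence $g\in L^\infty(\TT^d)$, and $\|D_n\|_\infty\le2\|g\|_\infty$ for
all~$n$.
\end{proof}

\section{Local form of the transfer function}\label{s:local}

We combine two classical devices: the semicontinuity argument of Gottschalk
and Hedlund \cite{GH}, and the eigenfunction argument of \cite{FKS} and
\cite{Petersen}. The Riemann integrability of the transfer function, which is
close to our first step, is proved in \cite{GL}.

\begin{proof}[Proof of Proposition~\ref{prop:local}]
The function $g=-\limsup_nD_n$ belongs to $L^\infty(\TT^d)$. From
$D_{n+1}=D_1+D_n(\cdot+\alpha)$ we obtain, almost everywhere,
\begin{equation}\label{eq:transfer}
g(\cdot+\alpha)-g=\chi_S-|S|,\qquad D_n=g(\cdot+n\alpha)-g .
\end{equation}
Let $M^+$ and $M^-$ be the essential supremum and infimum of $g$. By
ergodicity, for almost every $x$ these are the supremum and the infimum of
the sequence $(g(x+n\alpha))_{n\ge0}$. Hence there is a set
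$Y\subseteq\RR^d$ of full Lebesgue measure on which
\[
g=M^+-\sup_{n\ge0}D_n=M^--\inf_{n\ge0}D_n .
\]
Since $|\partial S|=0$, we may take $Y$ disjoint from $\partial S+\Gamma$.
Then every $D_n$ is continuous at the points of $Y$. The two formulas show
that $g|_Y$ is both upper and lower semicontinuous, so it is continuous.

As $\chi_S$ is integer-valued, \eqref{eq:transfer} shows that
$\mathrm{e}^{2\pi\mathrm{i}g}$ is an eigenfunction of the rotation. Distinct
characters of $\TT^d$ have distinct eigenvalues, so this function is a
constant multiple of a character. Thus there are $m\in\ZZ^d$ and
$\theta\in\RR$ such that
\[
u(x)=g(x)-m\cdot x-\theta
\]
is an integer for almost every $x$. After shrinking $Y$ by a null set, $u|_Y$
is continuous and integer-valued. It follows that $u$ is almost everywhere
constant on some open ball $B$. Since $u(x+k)=u(x)-m\cdot k$, the same is
true on each ball $B+k$ with $k\in\ZZ^d$.

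Put $U=B+\ZZ^d$. By \eqref{eq:transfer}, the function
$\sum_{a\le j<b}\chi_S(\cdot+j\alpha)$ differs by a constant from
$u(\cdot+b\alpha)-u(\cdot+a\alpha)$, almost everywhere. This gives the
required property.
\end{proof}

\section{Convex, smooth and definable sets}\label{s:shapes}

We now examine what a pairing means for each of these classes. The proof of
Theorem~\ref{thm:convex} begins here and is completed in
Section~\ref{s:hadwiger}.

\subsection{Convex bodies and smooth domains}

\begin{lem}\label{lem:convex}
A convex body $K$ with paired boundary is a polytope.
\end{lem}

\begin{proof}
Let $x\in E_i$. By (P2) and convexity, $K$ lies in the half-space
$\{y:(y-x)\cdot\nu_K(x)\le0\}$, and $K-\gamma_i$ lies in the opposite one.
Since $E_i\subseteq K\cap(K-\gamma_i)$, the set $E_i$ is contained in one
supporting hyperplane of $K$, and $E_i+\gamma_i$ is contained in another.

The support of $\nabla\ind_K$ is $\partial K$. Hence $\partial K$ is covered
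by finitely many supporting hyperplanes. Let $P\supseteq K$ be the
intersection of the corresponding half-spaces. The interior of $P$ is
connected, meets $K$ and misses $\partial K$. Therefore $P=K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:smooth}]
The boundary of $S$ is paired, by Theorem~\ref{thm:main}.

Suppose that $\partial S$ is analytic. Each of its finitely many components
$\Sigma$ encloses a bounded region $\Omega_\Sigma$. Call $\Sigma$ maximal if
$|\Omega_\Sigma|$ is as large as possible. On a maximal component, $\nu_S$
points out of $\Omega_\Sigma$. Indeed, otherwise the adjacent component of
$S$ would lie outside $\Sigma$, and its outer boundary would enclose a larger
region.

Fix a maximal $\Sigma$. The pairing gives $\gamma\in\Gamma$ and a component
$\Sigma'$ such that a subset of $\Sigma$ of positive $\Haus$-measure is sent
into $\Sigma'$ by $\gamma$, with reversed normals. By analytic continuation,
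$\Sigma'=\Sigma+\gamma$. So $\Sigma'$ is maximal and $\nu_S$ points into
$\Omega_{\Sigma'}$, a contradiction.

Now let $d$ be even. At $\Haus$-almost every point of $E_i$, the $C^2$
hypersurfaces $\partial S$ and $\partial S-\gamma_i$ agree to second order.
The normals are reversed and $d-1$ is odd, so the Gauss--Kronecker curvatures
of $\partial S$ at $x$ and at $x+\gamma_i$ are opposite. The total curvature
of $\partial S$ is therefore zero. By Hopf's theorem, it equals the Euler
characteristic of $S$ times the area of the unit sphere.
\end{proof}

\subsection{Overlaps of a definable hypersurface with its translates}

\begin{lem}\label{lem:overlap}
Let $M\subseteq\RR^d$ be bounded and definable, with $\dim M\le d-1$. Then
\[
\Sigma=\{v\in\RR^d:\ \dim(M\cap(M-v))=d-1\}
\]
is contained in finitely many affine hyperplanes, and $\Sigma\cap\Gamma$ is
finite.
\end{lem}

\begin{proof}
The set $\Sigma$ is bounded and definable. It does not change if we remove
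from $M$ a definable set of dimension less than $d-1$, so we may suppose that
$M$ is a $C^1$ hypersurface. Decompose $\Sigma$ into $C^1$ cells and let
$\sigma$ be one of them.

Let $\sigma'$ be a nonempty open definable subset of $\sigma$. All the fibres
over $\sigma'$ of the set
\[
\{(x,v)\in M\times\sigma':\ x+v\in M\}
\]
have dimension $d-1$, so this set has the dimension of $M\times\sigma'$. It
therefore contains a product $O\times\sigma''$ of nonempty open subsets, with
$\sigma''$ connected. Fix $x\in O$. For $v\in\sigma''$, the set $O+v$ is open
in $M$, so $T_{x+v}M=T_xM$. Since $x+\sigma''\subseteq M$, we get
$T_v\sigma\subseteq T_xM$ for all $v\in\sigma''$. Hence $\sigma''$ lies in an
affine hyperplane.

Let $A(v)$ be the affine hull of the germ of $\sigma$ at $v$. Let $\sigma_0$
be the set of points of $\sigma$ near which $A$ is constant and different
from $\RR^d$. It is open and definable. We have $A(v')\subseteq A(v)$ for
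$v'$ near $v$, so a point of $\sigma''$ at which $\dim A$ is minimal belongs
to $\sigma_0$. As $\sigma'$ was arbitrary, $\sigma_0$ is dense in $\sigma$.
Each of the finitely many components of $\sigma_0$ lies in an affine
hyperplane. These hyperplanes are closed, so they cover $\sigma$.

By Lemma~\ref{lem:discrete}, a bounded subset of an affine hyperplane
contains finitely many points of $\Gamma$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:definable}]
Apply Lemma~\ref{lem:overlap} to $M=\partial S$, and let
$F=\Sigma\cap\Gamma$. For $\gamma\in\Gamma\setminus F$, the set
$M\cap(M-\gamma)$ is negligible. Discard all the $\Gamma$-translates of these
countably many sets. In each remaining $\Gamma$-orbit, any two points of $M$
differ by an element of the finite set $F$. In particular,
\eqref{eq:balance} has finitely many nonzero terms there.

If the boundary is paired, then these terms cancel in pairs, outside a
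further negligible set. Conversely, if $S$ is balanced, then
Lemma~\ref{lem:match} applies to the relation $x-y\in\Gamma$, and the
boundary is paired. We conclude by Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
Definability cannot be replaced by convexity in
Theorem~\ref{thm:definable}. Let $d=2$. Since $\Gamma$ is dense, there is a
convex body $K=-K$ whose boundary consists of infinitely many edges with
endpoints in $\Gamma$, accumulating only at $\pm(1,0)$. The edge opposite to
$[p,q]$ is $[p,q]-(p+q)$. By Lemma~\ref{lem:discrete}, each orbit meets an
edge in a finite set, so $K$ is balanced. However, $K$ does not have bounded
remainder, by Theorem~\ref{thm:main} and Lemma~\ref{lem:convex}.
\end{example}

\section{Hadwiger invariants and equidecomposability}\label{s:hadwiger}

We first translate the balance condition into the vanishing of Hadwiger
invariants, and then compute the information that these invariants miss.

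\subsection{Proofs of Theorems \ref{thm:polytope} and \ref{thm:convex}}

\begin{notation}
Let $G$ be a group of translations of an affine subspace $V$. We write
$\Pol(V)_G$ for the quotient of $\Pol(V)$ by the subgroup generated by the
differences $f(\cdot+g)-f$ with $g\in G$. For an affine subspace
$W\subseteq V$, let $G_W$ be its stabilizer in $G$. If $W$ is a hyperplane of
$V$ with a positive side, and $f\in\Pol(V)$, choose coset representatives and
put
\[
f_W=\sum_{g\in G/G_W}\partial_W\big(f(\cdot+g)\big)\in\Pol(W).
\]
The sum is finite, because $f$ jumps across finitely many hyperplanes. The
class of $f_W$ in $\Pol(W)_{G_W}$ does not depend on the representatives. A
flag $\Phi$ in $W$ is also a flag in $V$, and
\begin{equation}\label{eq:descent}
H_\Phi^{G_W}(f_W)=H_\Phi^G(f).
\end{equation}
\end{notation}

When $L$ is a lattice of full rank, the next lemma is due to Lev and Liu
\cite{LL}. We need it for discrete groups of any rank.

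\begin{lem}\label{lem:lattice}
Let $L$ be a discrete group of translations of $V$, and let $f\in\Pol(V)$.
The following are equivalent:
\begin{enumerate}
\item the function $f^L=\sum_{\lambda\in L}f(\cdot+\lambda)$ vanishes almost
everywhere;
\item the class of $f$ in $\Pol(V)_L$ is zero;
\item $H^L_\Phi(f)=0$ for all flags $\Phi$ in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a fundamental domain $Q$ for $L$ which is the product of a
parallelepiped and an affine subspace. The finite sum
$f=\sum_\lambda f\ind_{Q+\lambda}$ has the same class in $\Pol(V)_L$ as
$f^L\ind_Q$. So (1) implies (2). Clearly (2) implies (3).

We show that (3) implies (1) by induction on $\dim V$, the case of a point
being trivial. For each hyperplane $W$ of $V$, equation \eqref{eq:descent}
and the inductive hypothesis give $(f_W)^{L_W}=0$. This function is the jump
of $f^L$ across $W$. Thus $f^L$, which is locally a finite combination of
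indicator functions of polytopes, has no jumps and is almost everywhere
constant. It is integrable on $Q$, with $\int_Qf^L=\int_Vf=0$. Hence the
constant is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polytope}]
Let $S$ be a polytope and $f=\ind_S$. Let $W$ be an affine hyperplane with
positive unit normal $n$. For almost every $x\in W$, the orbit $x+\Gamma$
avoids the facets of $S$ which are not parallel to $W$, and
\[
\sum_{\gamma\in\Gamma}\nu_S(x+\gamma)=-(f_W)^{\Gamma_W}(x)\,n .
\]
Here $\Gamma_W$ is discrete, by Lemma~\ref{lem:discrete}. Moreover, all the
terms of \eqref{eq:balance} vanish outside countably many hyperplanes. Since
$S$ is semialgebraic, Theorem~\ref{thm:definable} shows that $S$ has bounded
remainder if and only if
\begin{equation}\label{eq:facets}
(f_W)^{\Gamma_W}=0\quad\text{for every affine hyperplane }W .
\end{equation}
By Lemma~\ref{lem:lattice} and \eqref{eq:descent}, this is equivalent to the
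vanishing of all the invariants of rank less than $d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
By Theorem~\ref{thm:main} and Lemma~\ref{lem:convex}, we may suppose that $K$
is a polytope. It suffices to test \eqref{eq:facets}, with $f=\ind_K$, when
$W$ is the affine hull of a facet $F$.

If $K$ has an opposite facet $F'$ with $F'+\gamma\subseteq W$ for some
$\gamma\in\Gamma$, then we may take $f_W=\pm(\ind_F-\ind_{F'+\gamma})$.
Otherwise we may take $f_W=\pm\ind_F$, and both \eqref{eq:facets} and the
condition of the theorem fail. In the first case, \eqref{eq:facets} says that
$F$ and $F'+\gamma$ meet almost every $\Gamma_W$-orbit in $W$ in the same
number of points. This certainly holds if $F$ and $F'$ are
$\Gamma$-equidecomposable.

Conversely, suppose that it holds. Only finitely many $\Gamma_W$-translates
of $F$ and of $F'+\gamma$ meet a fundamental domain $Q$ chosen as in
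Lemma~\ref{lem:lattice}. Cut the part of $Q$ which they cover into polytopes
on which all their indicator functions are constant. Each piece has as many
translates in $F$ as in $F'+\gamma$. Matching these translates gives an
equidecomposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:hilbert}}

We first pass from $\Pol(\RR^d)_G$ to actual dissections. The argument is
Zylev's cancellation (see \cite{Sah}).

\begin{lem}\label{lem:zylev}
Let $G$ be dense in $\RR^d$. Two polytopes $A,B$ in $\RR^d$ are
$G$-equidecomposable if and only if $\ind_A$ and $\ind_B$ have the same class
in $\Pol(\RR^d)_G$.
\end{lem}

\begin{proof}
Write $\approx$ for $G$-equidecomposability, and $\sqcup$ for a union made
disjoint by translations in $G$. We ignore null sets.

If $E,X$ are polytopes with $|E|<|X|$, then $E\approx E'$ for some polytope
$E'\subseteq X$. To see this, choose $\eta>0$ small and then $\varepsilon>0$
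small. There are fewer cubes of the grid of mesh $\varepsilon$ meeting $E$
than cubes of the grid of mesh $(1+\eta)\varepsilon$ inside $X$. By density,
any small cube can be moved into any large one.

The ``only if'' part of the lemma is clear. Suppose that the classes agree,
and that $|A|=|B|>0$. There are polytopes $E_i$ and $g_i\in G$ with
$\ind_A+\sum\ind_{E_i}=\ind_B+\sum\ind_{E_i+g_i}$. Hence
$A\sqcup\bigsqcup E_i\approx B\sqcup\bigsqcup E_i$. After subdivision we have
$|E_i|<|A|/2$ for all $i$, and it suffices to cancel one piece at a time.

So let $\varphi\colon A\sqcup E\to B\sqcup E$ be an equidecomposition, with
$|E|<|A|/2$. The part of $A$ sent into $B$ has volume greater than $|E|$, so
it contains some $E'\approx E$. Then
\[
A\approx(A\setminus E')\sqcup E\approx(B\setminus\varphi(E'))\sqcup E
\approx B.\qedhere
\]
\end{proof}

The next computation uses the homology of $G$ with coefficients in polyhedral
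chains. This technique is familiar from scissors congruence \cite{Dupont} and
from the cohomology of cut-and-project tilings \cite{FHK}, where closely
related exact sequences appear. For a cohomological proof of the theorems of
Kesten and Oren, see \cite{KS}. The facts on group homology that we use are
in \cite[Chapters III and V]{Brown}.

\begin{prop}\label{prop:kernel}
Let $G$ be as in Theorem~\ref{thm:hilbert}, and let $\mathcal{N}$ be the
subgroup of $\Pol(\RR^d)_G$ on which all the invariants of rank less than $d$
vanish. There is an isomorphism $\Lambda^dG/R_G\to\mathcal{N}$ under which
$\det$ corresponds to the integral.
\end{prop}

\begin{proof}
Orient all affine subspaces, parallel ones in the same way. The group of
integral polyhedral $k$-chains is $\Ch_k=\bigoplus_{\dim V=k}\Pol(V)$. Coning
from the origin shows that the sequence of $G$-modules
\begin{equation}\label{eq:chains}
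0\to\Ch_d\to\Ch_{d-1}\to\dots\to\Ch_0\to\ZZ\to0
\end{equation}
is exact. Put $Z_{-1}=\ZZ$ and let $Z_k\subseteq\Ch_k$ be the kernel of the
next map, so that $Z_{d-1}\cong\Ch_d=\Pol(\RR^d)$. The sequences
$0\to Z_k\to\Ch_k\to Z_{k-1}\to0$ give connecting maps
\begin{equation}\label{eq:connect}
\Lambda^dG=H_d(G,\ZZ)\to H_{d-1}(G,Z_0)\to\dots\to
H_0(G,Z_{d-1})=\Pol(\RR^d)_G .
\end{equation}
Call their composition $\kappa$.

Given $g_1,\dots,g_d\in G$, the linear map sending the standard basis to
these vectors induces a morphism from the cubical chain complex of the
$\ZZ^d$-grid to \eqref{eq:chains}. By naturality,
$\kappa(g_1\wedge\dots\wedge g_d)$ is the class of the oriented
parallelepiped spanned by $g_1,\dots,g_d$, up to a sign depending only on
$d$. After adjusting this sign, we have $\int\kappa=\det$.

By Shapiro's lemma,
\[
H_q(G,\Ch_k)=\bigoplus_VH_q(G_V,\Pol(V)),
\]
where $V$ runs over representatives of the $G$-orbits of affine subspaces of
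dimension $k$. In particular, the image of the last map of
\eqref{eq:connect} is the kernel $\mathcal{N}'$ of
\[
\Pol(\RR^d)_G\to\bigoplus_W\Pol(W)_{G_W},\qquad f\mapsto(\pm f_W)_W .
\]

Suppose first that $G$ meets every linear hyperplane in a discrete group.
Such a group is free of rank less than $d$, so $R_G=0$. For $\dim V<d$,
cutting along the translates of a fundamental domain shows that $\Pol(V)$ is
induced from the trivial subgroup of $G_V$. Hence $H_q(G,\Ch_k)=0$ for $q>0$
and $k<d$. All the maps in \eqref{eq:connect} are therefore bijective, except
the last, which is injective. So $\kappa$ is an isomorphism onto
$\mathcal{N}'$. Finally $\mathcal{N}'=\mathcal{N}$, by
Lemma~\ref{lem:lattice} and \eqref{eq:descent}.

Suppose now that $d=2$. For a line $W$, let $\ZZ[W]$ be the free abelian
group on its points. It is a free $G_W$-module, and the sequence
\[
0\to\Pol(W)\to\ZZ[W]\to\ZZ\to0
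\]
is exact. We obtain an isomorphism $H_1(G_W,\Pol(W))\cong\Lambda^2G_W$ and an
exact sequence
\[
0\to G_W\to\Pol(W)_{G_W}\to\ZZ[W/G_W],
\]
in which $g\in G_W$ is sent to an oriented segment with vector $\pm g$. Thus
a class in $\Pol(W)_{G_W}$ vanishes if and only if its invariants of rank $0$
and $1$ vanish. This proves that $\mathcal{N}'=\mathcal{N}$.

Since $\Ch_0$ is free over $G$, the first map of \eqref{eq:connect} is an
isomorphism $\Lambda^2G\cong H_1(G,Z_0)$. The kernel of the second map is the
image of $H_1(G,\Ch_1)=\bigoplus_W\Lambda^2G_W$. By naturality, each summand
maps to $\Lambda^2G$ through the inclusion $G_W\subseteq G$. The sum of these
images is $R_G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hilbert}]
By moving pieces apart, every class in $\Pol(\RR^d)_G$ can be represented by
a difference $\ind_A-\ind_B$, with $A$ and $B$ polytopes. By
Lemma~\ref{lem:zylev}, statement (1) therefore says that the integral is
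injective on $\mathcal{N}$. By Proposition~\ref{prop:kernel}, this is
statement (2).
\end{proof}

\begin{example}
The Hadwiger invariants are not complete for every dense group. Let
$a,b,c>0$ be algebraically independent over $\QQ$. Let $G\subseteq\RR^2$ be
generated by the standard basis $e_1,e_2$ and by $u=(a,b)$, $v=(b,c)$. The
six determinants of pairs of generators are
\[
1,\quad b,\quad c,\quad -a,\quad -b,\quad ac-b^2 .
\]
So $\ker(\det)$ is generated by $\xi=e_1\wedge u+e_2\wedge v$. Since
$\xi\wedge\xi\ne0$, no nonzero multiple of $\xi$ is a product of two vectors,
and $R_G=0$. The parallelograms spanned by $(e_1,u)$ and by $(v,e_2)$ both
have area $b$, and all their other invariants vanish. Their difference is
$\kappa(\xi)\neq0$, so they are not $G$-equidecomposable.
\end{example}

\end{document}
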